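# On the large deviations of the optimal matching cost

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the transport cost, with exponent $p\ge1$, between $n$ independent points of $\mathbb R^d$, $d\ge3$, and either their common law or a second sample. For uniform points in the cube and $p<2d/(d-2)$, we prove that the normalized cost satisfies a large deviations principle with speed $n^{1-2/d}$. The deviations are created by smooth translations of the sample. The computation of the cost under translations also identifies its limit for non-uniform laws, for every $p\ge 1$. This closes the gap between the upper and lower bounds of Barthe and Bordenave, and proves the formula stated by Dobrić and Yukich in 1995.

## 1 Introduction and main results

Given two independent samples $(X_i)$ and $(X_i')$ of a law $\rho$ on $\mathbb R^d$, the optimal matching problem asks for the minimum of $\sum_{i\le n}|X_i-X'_{\tau(i)}|^p$ over the permutations $\tau$. In the plane this cost carries a logarithmic correction [1]. For $d\ge3$ and uniform points in a cube it is of order $n^{1-p/d}$, and the normalized cost has a limit. This was proved in [10] and [6] for $p=1$, in [4] and [9] for $p<d/2$, and in [14] for every $p\ge1$.

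When $\rho$ has a density $g$, one expects the same limit multiplied by $\int g^{1-p/d}$. Dobrić and Yukich [10] stated this for $p=1$, but Barthe and Bordenave [4] found a gap in their lower bound. They proved the expected upper bound, and a lower bound with a possibly smaller constant, defined by allowing points to be matched with the boundary. They left open whether the two constants agree. The same difficulty appears in [9] for the transport between a sample and its law. For $p=2$ it was overcome by Goldman, Huesmann and Trevisan [13], through the stability theory of quadratic transport, after the planar case was treated in [2]. We know of no proof for any other exponent $p\ge1$.

Less is known about the deviations. General tail bounds are given in [11]. For $p=1$, Ganesh and O'Connell [12] proved large and moderate deviations principles at scales much larger than the mean (see also [5]). At those scales the local structure of the sample plays no role. To our knowledge, the probability that the cost exceeds its mean by a fixed factor has not been determined at the exponential scale for any $p$.

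We treat both questions with the idea used by Augeri [3] for traces of random matrices, which in the Gaussian case goes back to Borell's work on Wiener chaos (see [16]). One computes the limit of the functional when the underlying variables are translated, and one shows that all other fluctuations are exponentially negligible. Here the translations are smooth vector fields whose size is the distance between neighbouring points.

Several other tools are borrowed. Stationary couplings were studied in [15]. The cut-off argument of Section 3 follows the usual scheme of stochastic homogenization [7]. Lower bounds by relaxed local problems appear in [4], and dyadic decompositions in [9, 11, 14]. The device of reserving a small part of the mass to carry corrections comes from [14].

### 1.1 Main results

Throughout, $d\ge3$, $p\ge1$ and $\Omega=[0,1]^d$. Let $\mu_n=\frac1n\sum_{i\le n}\delta_{X_i}$. We consider two models, indexed by the number $\kappa$ of samples. If $\kappa=1$ we set $\nu_n=\rho$, and if $\kappa=2$ we set $\nu_n=\frac1n\sum_{i\le n}\delta_{X'_i}$. With $W_p$ the Wasserstein distance, let

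$$M_n=n^{p/d}\,W_p(\mu_n,\nu_n)^p .$$

For $\kappa=2$, this is the matching cost divided by $n^{1-p/d}$.

The limits are described by a problem in infinite volume. In the *Poisson model*, $\mu$ is a Poisson process of intensity $1$ on $\mathbb R^d$, and $\nu$ is Lebesgue measure if $\kappa=1$, or an independent copy of $\mu$ if $\kappa=2$. Write $\omega=(\mu,\nu)$.

**1.1 Definition.** A *stationary partial plan* is a random measure $\Pi=k(\omega,x,y)\,\mu(dx)\nu(dy)$ whose marginals are almost surely at most $\mu$ and $\nu$. Here $k$ is measurable, takes values in $[0,1]$, and is invariant under simultaneous translations of $\omega,x,y$. It is a *stationary plan* if its marginals are equal to $\mu$ and $\nu$. With $z=y-x$, we set

$$\langle\Pi,F\rangle=\mathbb E\int \mathbf 1_\Omega(x)F(z)\,d\Pi(x,y),$$

$$\mathcal L(\xi)=\inf\big\{\langle\Pi,|z|^p\rangle:\ \Pi\text{ a stationary plan},\ \langle\Pi,z\rangle=\xi\big\},\qquad \beta=\mathcal L(0).$$

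By stationarity, $\mathbf 1_\Omega(x)$ may be replaced by $\mathbf 1_\Omega(y)$. Hence a stationary partial plan is a stationary plan exactly when $\langle\Pi,1\rangle=1$. We will see that $0<\beta<\infty$.

**1.2 Theorem.** *Let $g$ be the density of the absolutely continuous part of $\rho$.*

*(a) For every $\rho$, almost surely, $\liminf_n M_n\ge\beta\int_{\{g>0\}}g^{1-p/d}$.*

*(b) If $\rho$ has a density on $\Omega$ which is bounded and bounded away from $0$, then $\mathbb EM_n\to\beta\int_\Omega g^{1-p/d}$.*

**1.3 Corollary.** *Let $\kappa=2$ and $1\le p<d/2$. For every compactly supported $\rho$, almost surely, $M_n\to\beta\int g^{1-p/d}$.*

We now turn to the deviations. On a cube $Q$, we write $\operatorname{div}j=f$ when $\int_Q\nabla u\cdot j=-\int_Q uf$ for all $u\in C^\infty(\overline Q)$. This includes the condition of zero flux through the boundary. For $f$ in the space $L^2_0$ of square integrable functions of mean zero on $\Omega$, let

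$$\Phi(f)=\inf\Big\{\int_\Omega\mathcal L(j):\ j\in L^p(\Omega;\mathbb R^d),\ \operatorname{div}j=f\Big\}.$$

Large deviations principles (LDP) and good rate functions are understood as in [8].

**1.4 Theorem.** *Let $\rho$ be uniform on $\Omega$ and $1\le p<\frac{2d}{d-2}$. Then $(M_n)$ satisfies a LDP with speed $v_n=n^{1-2/d}$ and good rate function*

$$J_p(x)=\inf\Big\{\frac1{2\kappa}\int_\Omega f^2:\ f\in L^2_0,\ \Phi(f)=x\Big\}.$$

*This function is infinite for $x<\beta$, zero at $\beta$, and finite and positive for $x>\beta$. For $p=2$ and $x\ge\beta$,*

$$J_2(x)=\frac{\pi^2}{2\kappa}(x-\beta).$$

**1.5 Remark.** The bound on $p$ cannot be raised. With probability at least $e^{-2r^d}$, a given cube of side $rn^{-1/d}$ contains no $X_i$, as long as $r^d\le n/2$. For large $r$, transporting mass to its central part then contributes at least $c\,r^{d+p}/n$ to $M_n$, with conditional probability close to $1$. Hence $\mathbb P(M_n\ge x)\ge\exp(-C_xn^{d/(d+p)})$, which is $e^{-o(v_n)}$ when $p>2d/(d-2)$. We do not prove a LDP for $p\ge 2d/(d-2)$.

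## 2 Transport inequalities

We write $W$ for $W_p$, extended to finite measures of equal mass. Besides the triangle inequality, we use that $W^p$ is homogeneous of degree $1$ and subadditive in the pair of measures. In particular, adding the same measure to both arguments does not increase $W$. A *partial plan* from $\mu$ to $\nu$ is a measure whose marginals are at most $\mu$ and $\nu$. The unused parts $\mu',\nu'$ are its *remainders*.

We work in microscopic units. Let $L=n^{1/d}$ and $\Lambda=L\Omega$. Let $\mu,\nu,\lambda$ be the images of $n\mu_n,n\nu_n,n\rho$ under $x\mapsto Lx$. Then

$$nM_n=W(\mu,\nu)^p .$$

In the Poisson model, $\lambda$ is Lebesgue measure. Constants $C$ may change from line to line and never depend on $n$ or on the side of a cube, unless this is indicated.

### 2.1 Dyadic estimates

Let $Q$ be a cube of side $\ell$, and let $s=2^{-k}\ell$. For a function or measure $f$ on $Q$, let $f^{(s)}$ be its average over the dyadic subcubes of side $s$. Define the seminorm

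$$\|f\|_*=\inf\{\|j\|_p:\ \operatorname{div}j=f-f^{(\ell)}\}.$$

If $1\le r\le p$ and $1/r<1/p+1/d$, then

$$\|f-f^{(s)}\|_*\le Cs^{1+d/p-d/r}\|f\|_r. \tag{2.1}$$

For $s=\ell$ this is the dual form of the Sobolev–Poincaré inequality. The general case follows by adding the fields obtained in the subcubes.

If $f\ge0$ and $h\ge c>0$ are densities of equal mass on $Q$, then

$$W(f,h)\le p\,c^{1/p-1}\|f-h\|_*. \tag{2.2}$$

This known inequality [17, 14] follows from the Benamou–Brenier bound along the path $(1-t)f+th\ge tc$. Finally, if $Q=\ell\Omega$ and $e=\ell f(\ell\,\cdot)$, then

$$\|f\|_{*}=\ell^{d/p}\|e\|_{*}, \tag{2.3}$$

where the second seminorm is taken on $\Omega$.

In the rest of this section, $\lambda$ has a density between two positive constants, on which $C$ may depend. Averages of measures are taken with respect to $\lambda$, that is, $\mu^{(s)}=\sum_q\frac{\mu(q)}{\lambda(q)}\lambda|_q$. We only need a non-constant density for Theorem 1.2(b).

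**2.1 Lemma.** *Let $t_q=|\mu(q)/\lambda(q)-1|$. Summing over the subcubes $q$ of side $s<\ell$,*

$$W(\mu^{(s)},\mu^{(2s)})^p\le Cs^{p+d}\sum_q\min(t_q^p,t_q). \tag{2.4}$$

*If $\mu$ is a Poisson or binomial process with intensity $\lambda$, then for $1\le s\le \ell$ and $r\ge p$,*

$$\big\|W(\mu^{(s)},\mu^{(\ell)})\big\|_{L^r(\mathbb P)}\le C_r|Q|^{1/p}s^{1-d/2},\qquad \big\|W(\mu|_Q,\mu^{(\ell)})\big\|_{L^r(\mathbb P)}\le C_r|Q|^{1/p}. \tag{2.5}$$

*Proof.* Work in a cube of side $2s$, and let $t$ be the largest $t_q$ among its children. If $t\le1/2$, the two densities are bounded below and differ by at most $Ct$. By (2.1) and (2.2), the cost is at most $Cs^{p+d}t^p$. If $t>1/2$, the mass is at most $Cs^dt$, so any coupling costs at most $Cs^{p+d}t$. This proves (2.4).

Since $\|t_q\|_{L^r(\mathbb P)}\le C_rs^{-d/2}$, Minkowski's inequality bounds the $L^r$ norm of $W(\mu^{(s)},\mu^{(2s)})$ by $C_r|Q|^{1/p}s^{1-d/2}$. These bounds are summable because $d\ge3$. For the last estimate, note that $W(\mu|_Q,\mu^{(s_0)})^p\le C\mu(Q)$ for the side $s_0\in[1,2)$. ∎

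### 2.2 Completing a partial plan

**2.2 Lemma.** *Let $\mu,\nu,\gamma$ have equal masses. Let $\Pi$ be a partial plan from $\mu$ to $\nu$, with remainders $\mu',\nu'$. For every integer $N\ge1$,*

$$(1-N^{-1/p})W(\mu,\nu)\le\Big(\int|z|^pd\Pi\Big)^{1/p}+N\,W(\mu'+\gamma,\nu'+\gamma)+2N^{-1/p}W(\nu,\gamma).$$

*Proof.* Let $m_i=(1-\frac iN)\mu'+\frac iN\nu'+\frac1N\gamma$. One passes from $m_i$ to $m_{i+1}$ by replacing $(\mu'+\gamma)/N$ with $(\nu'+\gamma)/N$. Therefore $W(m_0,m_N)\le N\,W(\mu'+\gamma,\nu'+\gamma)$. Adding $\Pi$, we see that $W(\mu+\gamma/N,\nu+\gamma/N)$ is at most the sum of the first two terms on the right. Moreover,

$$W(\mu,\nu)\le W\big(\mu+\tfrac\mu N,\nu+\tfrac\nu N\big)\le W\big(\mu+\tfrac\gamma N,\nu+\tfrac\gamma N\big)+N^{-1/p}\big(W(\mu,\gamma)+W(\nu,\gamma)\big).$$

We conclude with $W(\mu,\gamma)\le W(\mu,\nu)+W(\nu,\gamma)$. ∎

For a cube $Q$ of side $\ell\ge1$, let $\mu^Q$ and $\nu^Q$ be the multiples of $\mu|_Q$ and $\nu|_Q$ of mass $\min(\mu(Q),\nu(Q))$. We write $\mu^Q-\xi$ for the translate of $\mu^Q$ by $-\xi$. With $0/0=0$, set

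$$Y_Q(\xi)=W(\mu^Q-\xi,\nu^Q)^p,\qquad V_Q=W(\mu|_Q,\mu^{(\ell)})^p+W(\nu|_Q,\nu^{(\ell)})^p,$$

$$\varepsilon_Q=\frac{|\mu(Q)-\nu(Q)|}{\max(\mu(Q),\nu(Q))},\qquad Z_Q=\varepsilon_Q\big(V_Q+\mu(Q)+\nu(Q)\big).$$

We have $Y_Q(\xi)^{1/p}\le|\xi|\mu(Q)^{1/p}+2V_Q^{1/p}$ and $\|\varepsilon_Q\|_{L^2(\mathbb P)}\le C\ell^{-d/2}$. So (2.5) gives

$$\|V_Q\|_{L^2(\mathbb P)}\le C|Q|,\qquad\|Y_Q(\xi)\|_{L^2(\mathbb P)}\le C_\xi|Q|,\qquad\mathbb EZ_Q\le C|Q|\ell^{-d/2}. \tag{2.6}$$

**2.3 Lemma.** *Let $\mu,\nu$ have mass $n$ on $\Lambda$, and divide $\Lambda$ into dyadic cubes $Q$ of side $\ell$. Let $S$ be a measurable map and $\xi_Q$ be vectors such that $|S(x)-x|\le b$ and $|S(x)-x+\xi_Q|\le\tau$ for $x\in Q$. Then*

$$\begin{aligned}(1-N^{-1/p})W(S_\#\mu,\nu)\le{}&\Big(\sum_QY_Q(\xi_Q)\Big)^{1/p}+\tau n^{1/p}+2N^{-1/p}\Big(\sum_QV_Q\Big)^{1/p}\\&+N\Big[(2+b)\Big(\sum_QZ_Q\Big)^{1/p}+W(\mu^{(\ell)},\nu^{(\ell)})\Big].\end{aligned}$$

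*Proof.* In each $Q$, take a coupling of $\mu^Q$ and $\nu^Q$ which is optimal for the cost $|z+\xi_Q|^p$. Their sum is a partial plan with remainders $\mu',\nu'$. Apply $S$ to its first coordinate, and use Lemma 2.2 with $\gamma=\nu^{(\ell)}$. This gives the first line.

For the second line, let $a=(\mu^{(\ell)}-\nu^{(\ell)})_+$ and $a'=(\nu^{(\ell)}-\mu^{(\ell)})_+$. In each cube, one of the two remainders is zero and the other is the fraction $\varepsilon_Q$ of the corresponding measure. Hence $\mu'(\Lambda)$, $W(\mu',a)^p$ and $W(\nu',a')^p$ are all at most $\sum_QZ_Q$. Also $W(S_\#\mu',\mu')\le b\,\mu'(\Lambda)^{1/p}$. Finally $a+\gamma=\mu^{(\ell)}+a'$, so that $W(a+\gamma,a'+\gamma)\le W(\mu^{(\ell)},\nu^{(\ell)})$. The triangle inequality now bounds $W(S_\#\mu'+\gamma,\nu'+\gamma)$ by the bracket. ∎

## 3 The stationary problem

In this section we work in the Poisson model. We compare $\mathcal L$ with two problems in a finite cube, one from below and one from above.

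### 3.1 A penalized problem

Let $\Theta=\mathbb R^d$ if $p>1$, and let $\Theta$ be the open unit ball if $p=1$. For $\theta\in\Theta$, the function $c_\theta(z)=|z|^p-\theta\cdot z$ is at least $\epsilon|z|^p-C$ for some $\epsilon,C>0$. For $K>0$, set

$$m_K(Q,\theta)=\min_\Pi\Big\{\int c_\theta(z)\,d\Pi+K\mu'(Q)\Big\},\qquad H_K(\theta)=\inf_\Pi\big\{\langle\Pi,c_\theta\rangle+K(1-\langle\Pi,1\rangle)\big\}.$$

The minimum is over the partial plans from $\mu|_Q$ to $\nu|_Q$, and the infimum is over the stationary partial plans. The function $H_K$ is finite and concave on $\Theta$, hence continuous. For $\theta\in\mathbb R^d$, let

$$H(\theta)=\inf_\xi\{\mathcal L(\xi)-\theta\cdot\xi\}.$$

**3.1 Lemma.** *(i) For every cube $Q$, $\mathbb Em_K(Q,\theta)\ge|Q|H_K(\theta)$.*

*(ii) The function $\mathcal L$ is finite, convex and even, $\mathcal L^{1/p}$ is $1$-Lipschitz, and $\mathcal L(\xi)\ge|\xi|^p$. Moreover $\beta=\min\mathcal L>0$.*

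*(iii) For $\theta\in\Theta$, $H_K(\theta)$ increases to $H(\theta)$ as $K\to\infty$.*

*Proof.* (i) Choose a minimizer $\Pi_0$ as a measurable function of $\omega$. Since $\mu$ is a sum of unit atoms, $\Pi_0$ has a density $k_0\le1$ with respect to $\mu\otimes\nu$, which we extend by $0$ outside $Q\times Q$. The function

$$k(\omega,x,y)=\frac1{|Q|}\int_{\mathbb R^d}k_0(\omega-h,x-h,y-h)\,dh$$

defines a stationary partial plan $\Pi$ with $\langle\Pi,F\rangle=|Q|^{-1}\mathbb E\int F(z)\,d\Pi_0$. This proves (i).

We next claim that *if $h=\sup_KH_K(\theta)$ is finite, then some stationary plan satisfies $\langle\Pi,c_\theta\rangle\le h$.* For integer $K$, take $\Pi_K$ within $1/K$ of the infimum defining $H_K(\theta)$. Then

$$\sup_K\langle\Pi_K,|z|^p\rangle<\infty,\qquad\langle\Pi_K,1\rangle\to1,\qquad\limsup_K\langle\Pi_K,c_\theta\rangle\le h.$$

The densities $k_K$ are bounded in $L^2$ of any finite measure equivalent to $\mathbb P(d\omega)\mu(dx)\nu(dy)$. By Mazur's lemma, we may replace them by convex combinations of later terms and assume that they converge almost everywhere. The three displayed properties are preserved.

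The function $k=\liminf k_K$ is translation invariant. By Fatou's lemma it defines a stationary partial plan $\Pi$. Dominated convergence on $\{|z|\le R\}$ and the moment bound give $\langle\Pi,1\rangle=1$. Fatou's lemma applied to $c_\theta+C\ge0$ then proves the claim.

(ii) We have $m_K(Q,0)\le Y_Q(0)+K|\mu(Q)-\nu(Q)|$. Letting $Q$ grow in (i) and using (2.6), we get $\sup_KH_K(0)<\infty$. By the claim, there is a stationary plan of finite cost.

Given a stationary plan $\Pi$ with density $k$, the density $k((\mu,\nu-\xi),x,y-\xi)$ defines a stationary plan $\Pi^\xi$. Since $(\mu,\nu-\xi)$ has the law of $\omega$, we have $\langle\Pi^\xi,F\rangle=\langle\Pi,F(\cdot+\xi)\rangle$. It follows that

$$\mathcal L(\xi)=\inf\{\langle\Pi,|z+\xi|^p\rangle:\ \Pi\text{ a stationary plan},\ \langle\Pi,z\rangle=0\}. \tag{3.1}$$

So $\mathcal L$ is finite and $\mathcal L^{1/p}$ is $1$-Lipschitz. Convex combinations and reflections of stationary plans are stationary plans. Thus $\mathcal L$ is convex and even, and its minimum is at $0$. Jensen's inequality gives $\mathcal L(\xi)\ge|\xi|^p$. Since $k\le1$, the quantity $\langle\Pi,\mathbf 1_{|z|\le r}\rangle$ is at most the volume of a ball of radius $r$, whence $\beta>0$.

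(iii) For $\theta\in\Theta$, $H(\theta)$ is the infimum of $\langle\Pi,c_\theta\rangle$ over the stationary plans. Hence $H_K(\theta)\le H(\theta)$, and the claim gives $H(\theta)\le\sup_KH_K(\theta)$. ∎

### 3.2 The cost under a translation

The next proposition shows that a stationary plan can be confined to a large cube at no extra cost per unit volume.

**3.2 Proposition.** *Let $Q=\ell\Omega$. Uniformly for $\xi$ in bounded sets,*

$$\limsup_{\ell\to\infty}\big(|Q|^{-1}\mathbb EY_Q(\xi)-\mathcal L(\xi)\big)\le0 .$$

*Proof.* Both $(\mathbb EY_Q(\xi)/|Q|)^{1/p}$ and $\mathcal L(\xi)^{1/p}$ are $1$-Lipschitz in $\xi$, so we may fix $\xi$. Let $\Pi$ be a stationary plan of finite cost with $\langle\Pi,z\rangle=0$. By (3.1), it suffices to bound the upper limit of $\mathbb EY_Q(\xi)/|Q|$ by $\langle\Pi,|z+\xi|^p\rangle$.

**Cut-off.** Fix $\delta\in(0,1/2)$. Let $\chi$ be smooth, with values in $[0,1]$, compactly supported in the interior of $\Omega$, and equal to $1$ on $[\delta,1-\delta]^d$. For a function $w$, write $w_\ell=w(\cdot/\ell)$. The measure

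$$\widehat\Pi=(1-\varepsilon_Q)\min(\chi_\ell(x),\chi_\ell(y))\,\Pi$$

is a partial plan from $\mu^Q$ to $\nu^Q$. Let $\alpha$ be the first marginal of $(\chi_\ell(x)-\chi_\ell(y))_+\Pi$, and $\alpha'$ the second marginal of $(\chi_\ell(y)-\chi_\ell(x))_+\Pi$. The remainders of $\widehat\Pi$ are, on $Q$,

$$\mu'=(1-\varepsilon_Q)\big((1-\chi_\ell)\mu+\alpha\big)+a\mu,\qquad\nu'=(1-\varepsilon_Q)\big((1-\chi_\ell)\nu+\alpha'\big)+a'\nu,$$

with $0\le a,a'\le\varepsilon_Q$. Since $|\chi_\ell(x)-\chi_\ell(y)|\le C_\chi|z|/\ell$, their common mass satisfies

$$\mathbb E\mu'(Q)\le(2d\delta+o(1))|Q|. \tag{3.2}$$

Let $s_0\in[1,2)$ be a dyadic fraction of $\ell$. We estimate the three parts of $\|(\mu'-\nu')^{(s_0)}\|_*$.

**The unequal masses.** By (2.1), $\|(a\mu-a'\nu)^{(s_0)}\|_*\le C\ell\,\varepsilon_Q\|(\mu+\nu)^{(s_0)}\|_p$. Since $\varepsilon_Q$ is of order $\ell^{-d/2}$, this is $o(|Q|^{1/p})$ in probability.

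**The boundary layer.** Let $\zeta=(1-\chi_\ell)(\mu-\nu)$ on $Q$. By (2.1), $\|\zeta^{(s_0)}\|_*\le C\sum_ss\|\zeta^{(s)}\|_p$, where $s$ runs over the dyadic sides between $s_0$ and $\ell$. At each point, $\zeta^{(s)}$ is centered and has $L^p(\mathbb P)$ norm at most $Cs^{-d/2}$. It vanishes outside a set of volume $C(\delta+s/\ell)|Q|$. Therefore

$$\big(\mathbb E\|\zeta^{(s_0)}\|_*^p\big)^{1/p}\le C|Q|^{1/p}\sum_ss^{1-d/2}(\delta+s/\ell)^{1/p}\le(C\delta^{1/p}+o(1))|Q|^{1/p}. \tag{3.3}$$

**The error made by the cut-off.** Let $e_\ell=\ell\,(\alpha-\alpha')^{(s_0)}(\ell\,\cdot)$, a function on $\Omega$. We show that $\|e_\ell\|_*\to0$ in probability.

For a cube $q$ of side $s_0$, Hölder's inequality gives

$$\ell\alpha(q)\le C_\chi\,\mu(q)^{1-1/p}\Big(\int_{x\in q}|z|^pd\Pi\Big)^{1/p},$$

and similarly for $\alpha'$. Take $r=1$ if $p=1$. Otherwise take $r\in[1,p)$ with $1/r<1/p+1/d$. Since $\mu(q)$ and $\nu(q)$ have moments of all orders,

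$$\sup_{\ell}\sup_{x\in\Omega}\mathbb E|e_\ell(x)|^r<\infty. \tag{3.4}$$

Let $w$ be smooth and compactly supported in $\mathbb R^d$. Up to an error $O(1/\ell)$ in $L^1(\mathbb P)$, the integral $\int_\Omega we_\ell$ equals $\ell^{1-d}\int w_\ell\,d(\alpha-\alpha')$. Moreover,

$$\int w_\ell\,d(\alpha-\alpha')=\int\Big[w_\ell(x)\big(\chi_\ell(x)-\chi_\ell(y)\big)+\big(w_\ell(x)-w_\ell(y)\big)\big(\chi_\ell(y)-\chi_\ell(x)\big)_+\Big]d\Pi .$$

The bracket differs from $-\ell^{-1}(w\nabla\chi)(x/\ell)\cdot z$ by at most

$$C_{\chi,w}\big(\mathbf 1_Q(x)+\mathbf 1_Q(y)\big)\min\big(|z|/\ell,\ |z|^2/\ell^2\big).$$

By dominated convergence, the integral of this bound has expectation $o(\ell^{d-1})$. Now $\Pi$ is a translation equivariant function of $\omega$, whose law is ergodic. The mean ergodic theorem gives

$$\ell^{-d}\int(w\nabla\chi)(x/\ell)\cdot z\,d\Pi\longrightarrow\Big(\int w\nabla\chi\Big)\cdot\langle\Pi,z\rangle=0\quad\text{in }L^1(\mathbb P).$$

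Thus $\int we_\ell\to0$ in $L^1(\mathbb P)$. By (3.4), this extends to the indicator functions of dyadic cubes. So $\|e_\ell^{(s)}\|_*\to0$ in probability for each fixed $s=2^{-m}$. By (2.1) and (3.4), $\mathbb E\|e_\ell-e_\ell^{(s)}\|_*$ tends to $0$ with $s$, uniformly in $\ell$. Hence $\|e_\ell\|_*\to0$ in probability. By (2.3), $\|(\alpha-\alpha')^{(s_0)}\|_*=o(|Q|^{1/p})$ in probability.

**Conclusion.** Let $\gamma$ be the uniform measure on $Q$ with the mass of $\mu^Q$. Let $G$ be the event that $\gamma$ has density at least $1/2$, and that the first and third parts above are at most $\delta|Q|^{1/p}$. Then $\mathbb P(G)\to1$. On $G$, we spread $\mu'$ and $\nu'$ over the cubes of side $s_0$ and use (2.2). This gives

$$W\big((\mu'-\xi)+\gamma,\nu'+\gamma\big)\le(C+|\xi|)\mu'(Q)^{1/p}+C\|\zeta^{(s_0)}\|_*+C\delta|Q|^{1/p}.$$

Apply Lemma 2.2 to $\mu^Q-\xi$ and $\nu^Q$, with the corresponding translate of $\widehat\Pi$, and take $L^p$ norms on $G$. By (2.6), $\mathbb E[Y_Q(\xi)\mathbf 1_{G^c}]=o(|Q|)$ and $\mathbb EW(\nu^Q,\gamma)^p\le C|Q|$. With (3.2) and (3.3), we obtain

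$$(1-N^{-1/p})\limsup_{\ell\to\infty}\Big(\frac{\mathbb EY_Q(\xi)}{|Q|}\Big)^{1/p}\le\langle\Pi,|z+\xi|^p\rangle^{1/p}+C_\xi N\delta^{1/p}+CN^{-1/p}.$$

The constants do not depend on $\chi$. We let $\delta\to0$ and then $N\to\infty$. ∎

## 4 The case of non-uniform distributions

Let $\mathbb E_t$ refer to the Poisson model in which both $\mu$ and $\nu$ have intensity $t$. We will use the following local approximation.

Let $F_Q$ be a function of $(\mu|_Q,\nu|_Q)$ which is bounded by $C\mu(Q)$ and Lipschitz in $\nu$ for the total variation norm. For $x\in\mathbb R^d$, let $Q=Q_n(x)$ be a cube containing $Lx$, with side in a fixed interval $[\ell,2\ell]$. Then, for almost every $x$ with $g(x)>0$,

$$\mathbb EF_Q-\mathbb E_{g(x)}F_Q\longrightarrow0. \tag{4.1}$$

Indeed, by Lebesgue's differentiation theorem, the total variation distance between $\lambda|_Q$ and $g(x)$ times Lebesgue measure on $Q$ tends to $0$. Each sample can thus be coupled with a Poisson process so that they agree in $Q$ with probability tending to $1$. Since $\mu(Q)$ is bounded in $L^2$, (4.1) follows.

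Both $m_K(Q,0)$ and $Y_Q(0)$ have the two required properties, with constants depending on $K$ and $\ell$. For the Lipschitz property, one keeps the part of an optimal plan which remains admissible. The rest is left unmatched in the first case, and coupled arbitrarily in the second.

We denote by $\partial_RQ$ the set of points of $Q$ within distance $R$ of its boundary.

*Proof of Theorem 1.2.* (a) Fix $K$ and $\ell$, let $R=K^{1/p}$, and tile $\mathbb R^d$ by cubes of side $\ell$. Let $\Pi$ be a coupling of $\mu$ and $\nu$. Its restriction to $Q\times Q$ is a partial plan. A pair with $x\in Q$ and $y\notin Q$ costs at least $K$, unless $x\in\partial_RQ$. Hence

$$nM_n\ge\sum_QF_Q,\qquad F_Q=\big(m_K(Q,0)-K\mu(\partial_RQ)\big)_+ .$$

Moving one point changes this sum by at most $4K$. By the bounded differences inequality and the Borel–Cantelli lemma, $\frac1n\sum_Q(F_Q-\mathbb EF_Q)\to0$ almost surely.

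A dilation by $t^{1/d}$ and Lemma 3.1(i) give

$$\ell^{-d}\,\mathbb E_tF_Q\ge t^{1-p/d}H_{Kt^{p/d}}(0)-2dKR\,t/\ell .$$

Since $\frac1n\sum_Q\mathbb EF_Q=\int\ell^{-d}\,\mathbb EF_{Q_n(x)}\,dx$, Fatou's lemma and (4.1) yield, almost surely,

$$\liminf_n M_n\ge\int_{\{g>0\}}g^{1-p/d}H_{Kg^{p/d}}(0)\,dx-\frac{2dKR}{\ell}.$$

Let $\ell\to\infty$ and then $K\to\infty$. Since $0\le H_K(0)\uparrow H(0)=\beta$, monotone convergence proves (a).

(b) The lower bound follows from (a) and Fatou's lemma. For the upper bound, divide $\Lambda$ into dyadic cubes with side in $[\ell,2\ell)$, and apply Lemma 2.3 with $S$ the identity. Since $\mu^{(L)}=\nu^{(L)}=\lambda$, the estimates (2.5) and (2.6) give

$$(1-N^{-1/p})(\mathbb EM_n)^{1/p}\le\Big(\frac1n\sum_Q\mathbb EY_Q(0)\Big)^{1/p}+CN\big(\ell^{-d/2p}+\ell^{1-d/2}\big)+CN^{-1/p}.$$

By (4.1), dominated convergence and a dilation,

$$\limsup_n\frac1n\sum_Q\mathbb EY_Q(0)\le\int_\Omega g^{1-p/d}\cdot\sup_{s\ge\ell(\inf g)^{1/d}}s^{-d}\,\mathbb E_1Y_{s\Omega}(0).$$

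By Proposition 3.2, the supremum is at most $\beta+o(1)$ as $\ell\to\infty$. We let $\ell\to\infty$ and then $N\to\infty$. ∎

*Proof of Corollary 1.3.* Barthe and Bordenave [4, Theorem 2] proved that, for $p<d/2$ and $\rho$ compactly supported, $\limsup_n M_n\le\beta^*\int g^{1-p/d}$ almost surely. Here $\beta^*$ is the almost sure limit of $M_n$ for the uniform law on $\Omega$. For that law, Theorem 1.2(a) and (b) together give $M_n\to\beta$ in $L^1$. Thus $\beta^*=\beta$, and Theorem 1.2(a) provides the matching lower bound. ∎

## 5 Large deviations of the matching cost

From now on $\rho$ is uniform on $\Omega$ and $p<2d/(d-2)$. We set

$$\sigma=1+\frac d{\max(p,2)}-\frac d2>0 .$$

### 5.1 Heuristics

This subsection is not used in the proofs. Suppose that $\mu_n-\nu_n$ is macroscopically close to $f/L$. This has probability about $\exp(-v_n\int f^2/2\kappa)$. The samples still look locally like Poisson processes. However, a coupling must now carry a mean displacement $j$ with $\operatorname{div}j=f$, which is of order one in microscopic units. Its cost per unit volume is $\mathcal L(j)$, so $M_n$ should be close to $\Phi(f)$.

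In the Gaussian case of [3], isoperimetry reduces the problem to arbitrary translations in a Euclidean ball. Here a ball of radius $\sqrt{v_n}$ in $\Omega^n$ allows every point to move by $n^{-1/d}$, which can destroy the local structure. We therefore use only smooth translations, and we control the smaller scales directly.

### 5.2 Outline of proof

For a function or measure $f$ on $\Omega$, let $f^{[m]}$ be its average over the dyadic cubes of side $2^{-m}$. Let $\phi_n=L(\mu_n-\nu_n)$. The main step is the following exponential equivalence.

**5.1 Proposition.** *For every $\epsilon>0$,*

$$\lim_{m\to\infty}\limsup_{n\to\infty}\frac1{v_n}\log\mathbb P\big(|M_n-\Phi(\phi_n^{[m]})|>\epsilon\big)=-\infty .$$

For fixed $m$, $\phi_n^{[m]}$ is $n^{1/d-1}$ times a sum of $n$ independent, identically distributed, bounded and centered vectors. These vectors lie in the space of step functions of mean zero, where their covariance is $\kappa$ times the identity for the $L^2$ scalar product. By the moderate deviations principle [8, Theorem 3.7.1],

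$$(\phi_n^{[m]})_n\text{ satisfies a LDP on this space, with speed }v_n\text{ and rate }\tfrac1{2\kappa}\|f\|_2^2. \tag{5.1}$$

Theorem 1.4 will follow from these two statements.

### 5.3 Deviations inequalities

We call a sequence of events *negligible* if $v_n^{-1}\log\mathbb P\to-\infty$. The model with $n$ points is the Poisson model on $\Lambda$ conditioned on an event of probability at least $c/n$. So an event which is negligible in the Poisson model remains negligible for $n$ points.

Divide $\Lambda$ into dyadic cubes with side in $[\ell,2\ell)$, where $\ell$ is fixed. Let $F_Q$ be functions of $(\mu|_Q,\nu|_Q)$, uniformly bounded by $C(\mu(Q)+\nu(Q))$. In the Poisson model they are independent and have uniformly bounded exponential moments. By Bernstein's inequality, their sum deviates by $\epsilon n$ with probability at most $2e^{-cn}$. Hence, for $n$ points and every $\epsilon>0$,

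$$\Big\{\Big|\sum_Q(F_Q-\mathbb E_1F_Q)\Big|>\epsilon n\Big\}\text{ is negligible.} \tag{5.2}$$

The next lemma controls the intermediate scales.

**5.2 Lemma.** *Let $A\ge1$ and $n$ be large. With probability at least $1-ne^{-Av_n}$, for all dyadic sides $1\le s_1\le s_2\le L$,*

$$W(\mu^{(s_1)},\mu^{(s_2)})\le Cn^{1/p}\big(s_1^{-1/4}+A^{1/2}(s_2/L)^\sigma\big),$$

*where $C$ depends only on $d$ and $p$.*

*Proof.* By Hölder's inequality we may assume $p\ge2$. We first work in the Poisson model, at a fixed side $s$. Let

$$a_q=s^d\min(t_q^2,t_q),\qquad b_q=(a_q-\sqrt s)_+,\qquad\Gamma(a)=\min\big(a,\ s^d(a/s^d)^{p/2}\big).$$

Then (2.4) reads $W(\mu^{(s)},\mu^{(2s)})^p\le Cs^p\sum_q\Gamma(a_q)$.

The Poisson tail bound gives $\mathbb P(a_q\ge x)\le2e^{-x/4}$, so $\mathbb Ee^{b_q/8}\le1+2e^{-\sqrt s/4}$. By Chernoff's inequality, with probability at least $1-e^{-Av_n}$,

$$\sum_qb_q\le8Av_n+16ns^{-d}e^{-\sqrt s/4}.$$

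The function $\Gamma$ is increasing and superadditive, and $\Gamma(a+b)\le C(\Gamma(a)+\Gamma(b))$. On this event, therefore,

$$\begin{aligned}\frac{s^p}n\sum_q\Gamma(a_q)&\le C\frac{s^p}{n}\Big(ns^{-d}\,\Gamma(\sqrt s)+\Gamma(Av_n)+ns^{-d}e^{-\sqrt s/4}\Big)\\&\le C\big(s^{-p/4}+A^{p/2}(s/L)^{p\sigma}\big).\end{aligned}$$

Here we used $\Gamma(a)\le s^d(a/s^d)^{p/2}$, $d\ge3$ and $v_n=L^{d-2}$. Take $p$-th roots and sum over $s$. There are $O(\log n)$ sides, and conditioning on $\mu(\Lambda)=n$ multiplies probabilities by $O(\sqrt n)$. ∎

### 5.4 The macroscopic cost

By (2.1), for $f\in L_0^2$,

$$\|f-f^{[m]}\|_*\le C2^{-m\sigma}\|f\|_2. \tag{5.3}$$

Thus the ball $B_R=\{f\in L_0^2:\|f\|_2\le R\}$ is compact for $\|\cdot\|_*$. By Lemma 3.1(ii), $\Phi^{1/p}$ is $1$-Lipschitz for this norm, and

$$\max(\beta^{1/p},\|f\|_*)\le\Phi(f)^{1/p}\le\beta^{1/p}+\|f\|_*. \tag{5.4}$$

We call $u\in C^\infty(\Omega)$ *admissible* if $\nabla u(x)\in\Theta$ for all $x$ in the closed cube $\Omega$.

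**5.3 Lemma.** *For $f\in L_0^2$,*

$$\Phi(f)=\sup_{u\text{ admissible}}\Big\{\int_\Omega H(\nabla u)-\int_\Omega uf\Big\}.$$

*Proof.* Integrating $\mathcal L(j)\ge H(\nabla u)+\nabla u\cdot j$ shows that the supremum is at most $\Phi(f)$.

Conversely, fix $j_0\in L^p$ with $\operatorname{div}j_0=f$. The functional $j\mapsto\int\mathcal L(j)$ is convex and continuous on $L^p$. By the Hahn–Banach theorem there is a field $\theta\in L^{p'}$, orthogonal to all fields of zero divergence, such that

$$\int\big(\mathcal L(j)-\theta\cdot j\big)\ge\Phi(f)-\int\theta\cdot j_0\qquad\text{for all }j\in L^p .$$

Taking the infimum over $j$ gives $\int H(\theta)+\int\theta\cdot j_0\ge\Phi(f)$. If $p=1$, this forces $|\theta|\le1$, because $\mathcal L(\xi)\le\beta+|\xi|$.

The field $\theta$ is curl-free in the interior of $\Omega$. Let $x_0$ be the center of $\Omega$, and let $\eta_t$ be a smooth probability density supported in the ball of radius $t/4$. Set

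$$\theta_t(x)=(1-t)(\theta*\eta_t)\big(x_0+(1-t)(x-x_0)\big).$$

Then $\theta_t=\nabla u_t$ with $u_t$ admissible, and $-\int u_tf=\int\theta_t\cdot j_0\to\int\theta\cdot j_0$ as $t\to0$. The function $\beta-H$ is convex, nonnegative, and zero at the origin. By Jensen's inequality,

$$\int(\beta-H(\theta_t))\le(1-t)^{-d}\int(\beta-H(\theta)).$$

Letting $t\to0$ ends the proof. ∎

### 5.5 An exponential equivalence

*Proof of Proposition 5.1.* Fix $R\ge1$. We call a sequence of events *small* if $\limsup v_n^{-1}\log\mathbb P\le-R^2/2\kappa$. By (5.1), the event $\{\phi_n^{[m]}\notin B_R\}$ is small for every $m$. Since $R$ is arbitrary, it suffices to show that $|M_n-\Phi(\phi_n^{[m]})|\le\epsilon$ outside a small event, for all large $m$.

**First step: the lower estimate.** Let $u$ be admissible. Set

$$U=L\,u(\cdot/L),\qquad G(x,y)=|z|^p-U(y)+U(x).$$

For an optimal coupling $\Pi$ of $\mu$ and $\nu$,

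$$M_n=\frac1n\int G\,d\Pi-\int u\,d\phi_n .$$

By Lemma 3.1(iii), we can choose $K$ with $\int H_K(\nabla u)\ge\int H(\nabla u)-\epsilon/8$. Since $G\ge|z|^p-\|\nabla u\|_\infty|z|$, there are constants $C_u$ and $R_0$ such that $G\ge-C_u$ everywhere and $G\ge K$ for $|z|>R_0$.

Divide $\Lambda$ into dyadic cubes $Q$ with side in $[\ell,2\ell)$ and centers $x_Q$. Let $\theta_Q=\nabla u(x_Q/L)$. On $Q\times Q$ we have $G=c_{\theta_Q}(z)+O(1/L)$. Arguing as in the proof of Theorem 1.2(a), we get

$$\int G\,d\Pi\ge\sum_Q\big(m_K(Q,\theta_Q)-(K+C_u)\mu(\partial_{R_0}Q)\big)-O(n/L).$$

Take $\ell$ large, so that the boundary terms have small expectation. By (5.2), Lemma 3.1(i) and the continuity of $H_K$, outside a negligible event,

$$\frac1n\int G\,d\Pi\ge\int H(\nabla u)-\frac\epsilon4 .$$

Next, $\|u-u^{[m]}\|_\infty=O(2^{-m})$. By Hoeffding's inequality,

$$\mathbb P\Big(\Big|\int u\,d\phi_n-\int u\,\phi_n^{[m]}\Big|>\frac\epsilon4\Big)\le2\exp(-c_u\epsilon^24^mv_n).$$

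This event is small when $m$ is large.

The maps $f\mapsto\int uf$ and $\Phi$ are continuous for $\|\cdot\|_*$. By Lemma 5.3 and compactness, finitely many admissible functions achieve the supremum within $\epsilon/2$ at every $f\in B_R$. A union bound gives $M_n\ge\Phi(\phi_n^{[m]})-\epsilon$ outside a small event.

**Second step: the upper estimate.** Let $N\ge2$ be an integer and $\eta=N^{-2}$. In this step, $C$ depends only on $d$ and $p$.

Smooth fields with compact support in the interior of $\Omega$ are dense in $L^p$. By compactness of $B_R$, there is a finite family $\mathcal J$ of such fields with the following property: for every $f\in B_R$, some $j\in\mathcal J$ satisfies

$$\|f-\operatorname{div}j\|_*<\eta,\qquad\Big(\int\mathcal L(j)\Big)^{1/p}<\Phi(f)^{1/p}+\eta. \tag{5.5}$$

Fix $j\in\mathcal J$ and translate the sample by $j$, setting

$$T(x)=x+j(x/L),\qquad\tilde\mu=T_\#\mu .$$

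For large $n$, $T$ is a diffeomorphism of $\Lambda$. The points of $\tilde\mu$ are independent, and their density with respect to the uniform law is

$$1-L^{-1}(\operatorname{div}j)(\cdot/L)+O(L^{-2}).$$

The likelihood ratio of the whole sample thus has second moment $(1+O(L^{-2}))^n$. By the Cauchy–Schwarz inequality, for every measurable set $E$,

$$\mathbb P\big((\tilde\mu,\nu)\in E\big)\le e^{C_jv_n}\,\mathbb P\big((\mu,\nu)\in E\big)^{1/2}. \tag{5.6}$$

In particular, (5.2) also holds for $(\tilde\mu,\nu)$.

We apply Lemma 2.3 to $(\tilde\mu,\nu)$, on cubes of side $s_1\in[\ell,2\ell)$, with

$$S=T^{-1},\qquad\xi_Q=j(x_Q/L),\qquad b=\|j\|_\infty,\qquad\tau=O(1/L).$$

Note that $S_\#\tilde\mu=\mu$. By Proposition 3.2, (2.6) and (5.2), we can fix $\ell\ge\eta^{-4}$ so large that, outside a negligible event,

$$\Big(\frac1n\sum_QY_Q(\xi_Q)\Big)^{1/p}\le\Big(\int\mathcal L(j)\Big)^{1/p}+\eta,\qquad(2+b)\Big(\frac1n\sum_QZ_Q\Big)^{1/p}\le\eta,\qquad\frac1n\sum_QV_Q\le C.$$

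It remains to estimate $W(\tilde\mu^{(s_1)},\nu^{(s_1)})$. Let $s_2=2^{-m}L$. Use Lemma 5.2 with $A=2(C_j+R^2)$, together with (5.6). For all large $m$, outside a small event,

$$W(\tilde\mu^{(s_1)},\tilde\mu^{(s_2)})+W(\nu^{(s_1)},\nu^{(s_2)})\le C\eta\,n^{1/p}.$$

Outside a negligible event, $\nu^{(s_2)}\ge1/2$. Then (2.2) and (2.3) give

$$W(\tilde\mu^{(s_2)},\nu^{(s_2)})\le Cn^{1/p}\|\tilde\phi_n^{[m]}\|_*,$$

where $\tilde\phi_n$ is defined like $\phi_n$, from the translated sample.

For a dyadic cube $q\subset\Omega$ of side $2^{-m}$, the difference $\tilde\mu(Lq)-\mu(Lq)$ is a sum of $n$ independent variables bounded by $1$. Each is nonzero with probability $O(1/L)$ and has mean $-L^{-1}\int_q\operatorname{div}j+O(L^{-2})$. By Bernstein's inequality, a deviation of order $n/L$ has probability at most $2e^{-cn/L}$, which is negligible. Hence $\tilde\phi_n^{[m]}$ is arbitrarily close to $\phi_n^{[m]}-(\operatorname{div}j)^{[m]}$ outside a negligible event. With (5.3), for all large $m$,

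$$\|\tilde\phi_n^{[m]}\|_*\le\|\phi_n^{[m]}-\operatorname{div}j\|_*+\eta .$$

Collecting these bounds, we find that for all large $m$, outside a small event, every $j\in\mathcal J$ satisfies

$$(1-N^{-1/p})M_n^{1/p}\le\Big(\int\mathcal L(j)\Big)^{1/p}+CN\big(\eta+\|\phi_n^{[m]}-\operatorname{div}j\|_*\big)+CN^{-1/p}.$$

When $\phi_n^{[m]}\in B_R$, choose $j$ by (5.5). Since $N\eta\le N^{-1/p}$, this gives

$$(1-N^{-1/p})M_n^{1/p}\le\Phi(\phi_n^{[m]})^{1/p}+CN^{-1/p}.$$

The function $\Phi$ is bounded on $B_R$. Taking $N$ large enough in terms of $R$ and $\epsilon$, we conclude that $M_n\le\Phi(\phi_n^{[m]})+\epsilon$ outside a small event. ∎

### 5.6 A large deviations principle for $M_n$

*Proof of Theorem 1.4.* The balls $B_R$ are compact and $\Phi$ is continuous for $\|\cdot\|_*$. It follows that $\{J_p\le R^2/2\kappa\}=\Phi(B_R)$, which is compact. So $J_p$ is a good rate function.

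**Upper bound.** Let $F$ be closed, and let $F^\epsilon$ be its closed $\epsilon$-neighbourhood. By (5.1), for every $m$,

$$\limsup_n\frac1{v_n}\log\mathbb P\big(\Phi(\phi_n^{[m]})\in F^\epsilon\big)\le-\inf_{F^\epsilon}J_p .$$

By Proposition 5.1, the same bound holds for $\mathbb P(M_n\in F)$. Since $J_p$ is good, $\inf_{F^\epsilon}J_p\to\inf_FJ_p$ as $\epsilon\to0$.

**Lower bound.** Let $\Phi(f)=x$ and $\epsilon>0$. By (5.3), $|\Phi(f^{[m]})-x|<\epsilon$ for large $m$. Since $\|f^{[m]}\|_2\le\|f\|_2$, (5.1) gives

$$\liminf_n\frac1{v_n}\log\mathbb P\big(|\Phi(\phi_n^{[m]})-x|<\epsilon\big)\ge-\frac1{2\kappa}\|f\|_2^2 .$$

By Proposition 5.1 with $m$ large, the same bound holds for $\mathbb P(|M_n-x|<2\epsilon)$. This proves the LDP. The remaining assertions are proved in the next subsection.

### 5.7 Computation of the rate function

Let $S_p$ be the supremum of $\|f\|_*/\|f\|_2$ over the nonzero $f\in L^2_0$. It is finite by (2.1). By (5.4), $J_p=+\infty$ below $\beta$, and $J_p(\beta)=0$. For $x\ge\beta$, (5.4) and the continuity of $t\mapsto\Phi(tf)$ give

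$$\frac{(x^{1/p}-\beta^{1/p})^2}{2\kappa S_p^2}\le J_p(x)\le\frac{x^{2/p}}{2\kappa S_p^2}.$$

Thus $J_p$ is finite and positive above $\beta$.

When $p=2$, expanding the square in (3.1) gives $\mathcal L(\xi)=\beta+|\xi|^2$. Therefore $\Phi(f)=\beta+\|f\|_*^2$, and $J_2(x)=(x-\beta)/(2\kappa S_2^2)$. Finally, $S_2^{-2}$ is the first nonzero Neumann eigenvalue of the unit cube, which equals $\pi^2$. ∎
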